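\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{point}[theorem]{\S}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\tp}{\tilde p}
\DeclareMathOperator{\re}{Re}

\title{Cover-Free Families Below the Erd\H{o}s--Frankl--F\"uredi Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family $\mc F$ of subsets of $[n]$ is \emph{cover-free} if no member is contained in the union of two others. Such families were introduced by Kautz and Singleton~\cite{KS64} as superimposed codes. In 1982, Erd\H{o}s, Frankl and F\"uredi~\cite{EFF82}, and independently D'yachkov and Rykov~\cite{DR82}, proved that $|\mc F|\le(5/4)^{n+o(n)}$, and it has remained open whether the base $5/4$ is optimal.

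We show that it is not. There is an absolute constant $c>0$ such that, for all large $n$,
\[
|\mc F|\le (5/4-c)^n .
\]
The proof starts from the pairing technique that Bhandari and Khetan~\cite{BK25} developed for trifferent codes. We attach a box of sets to each pair of members, and use the disjointness of these boxes to control the low-degree Fourier coefficients of a distribution supported on them. Analytic continuation in a noise parameter then shows that some box contains a set lying in a second member, which is impossible. As a consequence, the D'yachkov--Rykov bound on the rate of $r$-cover-free families is not tight for any $r\ge2$.
\end{abstract}

\section{Introduction}

This paper concerns the largest possible size of the following kind of set system.

\begin{definition}[Cover-Free Families]
Let $r\ge1$ be an integer. A family $\mc F$ of subsets of $[n]=\{1,\dots,n\}$ is \emph{$r$-cover-free} if no member of $\mc F$ is contained in the union of at most $r$ other members. We write $M_r(n)$ for the largest size of such a family, and we say \emph{cover-free} for $2$-cover-free.
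\end{definition}

Cover-free families were introduced by Kautz and Singleton~\cite{KS64}. They are also known as superimposed codes and, in non-adaptive group testing, as disjunct matrices. The case $r=1$ is settled by Sperner's theorem. For $r=2$, Erd\H{o}s, Frankl and F\"uredi~\cite{EFF82} showed that, for large $n$,
\[
1.134^n\le M_2(n)\le (5/4)^{n+o(n)},
\]
and D'yachkov and Rykov~\cite{DR82} obtained the same upper bound. Much later work deals with large $r$. See \cite{EFF85,Rus94,Fur96,DVPS14} for bounds on the growth rate, and the recent papers \cite{HL26,HZ26} for the least $n$ with $M_r(n)>n$. To the best of our knowledge, the base $5/4$ has not been improved since 1982.

The classical argument is short. Call a set \emph{private} if it lies in exactly one member. Whenever a member is split into two parts, one of the parts is private. If all members have even size $w$, it follows that each of them has at least $\frac12\binom{w}{w/2}$ private subsets of size $w/2$, and so
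\begin{equation}\label{eq:EFF}
|\mc F|\le 2\binom{n}{w/2}\Big/\binom{w}{w/2}.
\end{equation}
The right-hand side is $(5/4)^{n+o(n)}$ when $w$ is about $2n/5$, and is exponentially smaller for other densities. For fixed $w$, the bound \eqref{eq:EFF} is asymptotically tight, by R\"odl's packing theorem~\cite{Rodl85}. There are two natural ways to try to improve it when $w$ is linear in $n$, and each meets an obstacle.

\begin{enumerate}
\item The families that attain \eqref{eq:EFF} for fixed $w$ are packings, in which two members share at most half of their points. For $w\approx 2n/5$, standard bounds for constant-weight codes show that packings are exponentially smaller than $(5/4)^n$. However, a cover-free family need not be a packing. A member $x$ may share far more than half of its points with many other members $y$, as long as the differences $x\setminus y$ pairwise intersect.

\item One can instead try to exploit these large intersections. In a family close to the bound, they make an $e^{-o(n)}$ fraction of the sets of size slightly below $w/2$ private. Supersets of a private set lie in at most one member, whereas a comparable fraction of slightly larger sets lie in many members. Unfortunately, density alone gives no contradiction. An increasing family and a decreasing family can both be this dense and still be disjoint, as the sets containing and avoiding a fixed point show.
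\end{enumerate}

We get past these obstacles by looking at how the private sets produced by \emph{pairs} of members are distributed. This gives our main result.

\begin{theorem}[Main Result]\label{thm:main}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$, every cover-free family $\mc F$ of subsets of $[n]$ satisfies
\[
|\mc F|\le\left(\frac54-c\right)^n .
\]
\end{theorem}

The proof is in Section~\ref{sec:main}. The constant it gives is extremely small, and we do not estimate it.

Our starting point is the pairing technique of Bhandari and Khetan~\cite{BK25}, which they have developed further in \cite{BK26}. They attach a product set, or a tensor product of subspaces, to each pair of words of a trifferent code. These objects are disjoint, or orthogonal, and their total size is estimated by expanding a product over the coordinates into a sum over subsets. We attach to an ordered pair $x\ne y$ of members the box
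\[
\{T:\ x\setminus y\subseteq T\subseteq x\}.
\]
Every set in this box is private, so boxes with different first members are disjoint. We then use an expansion over subsets of the same kind, but estimate it one degree at a time.

\begin{point}[Proof overview]
Suppose that $|\mc F|=(5/4)^{n-o(n)}$, and let $h$ be a small multiple of $n$. Take a random member $x$ and a random subset $A\subseteq x$ of size $w/2+h$. Remove from $A$ a random set $G$ of about $4h$ points, and call the remainder $T$.
\begin{enumerate}
\item \textbf{Many nearly independent partners.} At least about $4^h$ members $y$ contain $x\setminus A$. The disjointness of the boxes forces their traces $y\cap A$ to intersect almost like independent random sets of density $1/4$. Let $p$ be the density, relative to the law of $G$, of the distribution obtained by drawing $G$ inside one of these traces. Wherever $p>0$, the set $T$ is private. Moreover, $p$ has a gap in its Fourier spectrum. We write $\tp$ for the part of $p$ below the gap.

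\item \textbf{A function that detects private sets.} Let $g(T)$ be the probability that $T$ still lies in some member after a few random points are added to it. This is tiny if $T$ is private, and is much larger for almost all $T$ in our experiment. Hence $\E[\tp\,p\,g]$ is much smaller than $\E[\tp^2g]$.

\item \textbf{Analytic continuation.} If $g$ is replaced by a heavily smoothed version of itself, then it can hardly tell $p$ from $\tp$, because of the gap. The two expectations then almost agree. Their difference is an analytic function of the amount of smoothing, and a second moment computation over pairs of boxes bounds it on a half-plane. The three-lines theorem shows that the expectations almost agree for $g$ itself, which contradicts the previous step.
\end{enumerate}
\end{point}

Besides the pairing technique and the private sets of \cite{EFF82,DR82}, we borrow three standard ideas. Lemma~\ref{lem:vectors} is the argument behind the Johnson bound~\cite{Joh62}. The function $\tp$ is a low-degree likelihood ratio, as studied in hypothesis testing~\cite{KWB19}. The three-lines theorem has been used to undo noise before, for example in population recovery~\cite{PSW17}.

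\subsection*{Unions of more than two members}

Let $R_r=\limsup_{n\to\infty}\frac1n\log_2M_r(n)$, let $H$ be the binary entropy function in bits, and put
\[
\varphi_r(\alpha)=H(\alpha/r)-\alpha H(1/r).
\]
D'yachkov and Rykov~\cite{DR82} (see also \cite{DVPS14}) proved that $R_r\le\overline R_r$, where
\[
\overline R_2=\log_2\frac54,\qquad
\overline R_r=\max_{0\le\alpha\le1}\min\bigl\{\varphi_r(\alpha),\,(1-\alpha)\overline R_{r-1}\bigr\}\quad(r\ge3).
\]
The gain in Theorem~\ref{thm:main} survives every step of this recursion (see Section~\ref{sec:r}).

\begin{theorem}[$r$-Cover-Free Families]\label{thm:r}
For every $r\ge2$ we have $R_r<\overline R_r$.
\end{theorem}

\begin{point}[Discussion \& Open Questions]
Theorem~\ref{thm:main} shows that $5/4$ is not the right base, but it does not determine the right one. Our argument applies only to families that are very close to the old bound, and most of the loss comes from continuing analytically over a long distance.
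\begin{quote}
\emph{Q1. Can the method give a numerically significant improvement, such as $M_2(n)\le1.24^n$?}
\end{quote}
For large $r$, the known lower and upper bounds on $R_r$ have orders $1/r^2$ and $(\log r)/r^2$. Theorem~\ref{thm:r} does not change these orders.
\begin{quote}
\emph{Q2. Can one obtain a gain that grows with $r$ by using the boxes of several members at once?}
\end{quote}
\end{point}

\section{Technical Preliminaries}\label{sec:prelim}

\begin{point}[Notation]
Let $\mc F$ be a family of $M$ subsets of $[n]$, each of size $w$. The \emph{degree} $\deg(T)$ of a set $T$ is the number of members containing it, so $T$ is private if $\deg(T)=1$. A \emph{random $t$-flag} is a pair $(x,T)$ in which $x$ is uniform in $\mc F$ and $T$ is a uniform $t$-subset of $x$. Put
\[
\lambda(t)=\frac{\binom nt}{M\binom wt},\qquad q(T)=\deg(T)\,\lambda(|T|).
\]
The second entry of a random $t$-flag equals a given $t$-set $U$ with probability $q(U)/\binom nt$.

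We write $\pi_u$ for the law of a random subset containing each point independently with probability $u$. The functions
\[
\psi^u_J(U)=\prod_{i\in J}\frac{\one[i\in U]-u}{\sqrt{u(1-u)}}
\]
form an orthonormal basis of $L^2(\pi_u)$; see \cite[Chapter~8]{OD14}. We write $f^{=j}$, $f^{\le j}$ and $f^{>j}$ for the parts of $f$ with $|J|=j$, $|J|\le j$ and $|J|>j$. For $0\le\rho\le1$, multiplying each $f^{=j}$ by $\rho^j$ is an averaging operator (the noise operator).

Finally, let $u<u'$, let $S\sim\pi_{u'}$, and form $T$ by keeping each point of $S$ independently with probability $u/u'$. Then $T\sim\pi_u$, and a computation in one coordinate gives
\begin{equation}\label{eq:subsample}
\E\bigl[\psi^{u'}_J(S)\mid T\bigr]=\rho^{|J|}\psi^u_J(T),\qquad\text{where}\quad 1-\rho^2=\frac{u'-u}{u'(1-u)} .
\end{equation}
\end{point}

The first lemma collects the counting arguments that we need.

\begin{lemma}[Degrees in a Random Flag]\label{lem:flag}
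Let $(x,T)$ be a random $t$-flag.
\begin{enumerate}[(i)]
\item For every $N>0$ we have $\Pr[\deg(T)\le N]\le N\lambda(t)$.
\item If $\mc F$ is cover-free, then $\Pr[\deg(T)\ge2]\le\lambda(w-t)$.
\item If $\mc F$ is cover-free and $t\le t'\le w$, then $\Pr[q(T)\ge2\lambda(t')]\le2\lambda(w-t')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), each $t$-set of degree at most $N$ has probability at most $N\lambda(t)/\binom nt$.

For (ii), if $T$ is not private then $x\setminus T$ is private, since otherwise two other members would cover $x$. Apply (i) with $N=1$ to the random $(w-t)$-flag $(x,x\setminus T)$.

For (iii), extend $T$ to a uniform $t'$-subset $T'$ of $x$, so that $(x,T')$ is a random $t'$-flag. Given $T$, the member $x$ is uniform among those containing $T$. Hence
\[
\Pr[T'\text{ is private}\mid T]\le\frac{\binom{n-t}{t'-t}}{\deg(T)\binom{w-t}{t'-t}}=\frac{\lambda(t')}{q(T)} .
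\]
If $q(T)\ge2\lambda(t')$, then $T'$ is therefore non-private with conditional probability at least $1/2$. Now apply (ii) to $T'$.
\end{proof}

The next lemma says that only a few vectors in a nearly obtuse system can correlate with a given vector.

\begin{lemma}\label{lem:vectors}
Let $m,\eta>0$. Let $\mathbf a,\mathbf v_1,\mathbf v_2,\dots$ be real vectors of squared norm at most $m$, with $\langle\mathbf v_i,\mathbf v_j\rangle\le\eta m$ for $i\ne j$. Then at most $1/\eta$ indices $i$ satisfy $|\langle\mathbf a,\mathbf v_i\rangle|\ge2\sqrt\eta\,m$.
\end{lemma}

\begin{proof}
Suppose that $\ell$ of these indices have inner products of the same sign. The sum of the corresponding vectors has squared norm at most $\ell m+\ell^2\eta m$. By Cauchy--Schwarz, $4\eta\ell^2m^2\le m(\ell m+\ell^2\eta m)$, so $\ell\le1/(3\eta)$.
\end{proof}

We also need a special case of the two-constants theorem.

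\begin{lemma}[Continuation from a Ray]\label{lem:ray}
Let $K>1$ and $\tau=\frac2\pi\arcsin(1/K)$. Let $\Phi$ be an entire function with $|\Phi(z)|\le B_0$ whenever $\re z\ge0$, and $|\Phi(z)|\le B_1$ for all real $z\ge K$. Then $|\Phi(1)|\le B_0^{1-\tau}B_1^{\tau}$.
\end{lemma}

\begin{proof}
The map $s\mapsto K\sin s$ sends the strip $0\le\re s\le\pi/2$ into the half-plane $\re z\ge0$, and it sends the line $\re s=\pi/2$ into $[K,\infty)$. Apply Hadamard's three-lines theorem~\cite[Theorem~12.8]{Rud87} to $\Phi(K\sin s)$ at the point $s=\arcsin(1/K)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Suppose that the theorem is false. Then, along some sequence $n\to\infty$, there are cover-free families $\mc F$ of size $M\ge(5/4)^ne^{-\theta_nn}$, where $\theta_n\to0$. We shall enlarge $\theta_n$ a few times, keeping $\theta_n\to0$. By passing to the most popular size, and adding one new point to every member if necessary, we may assume that all members have the same even size $w$.

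Parts (i) and (ii) of Lemma~\ref{lem:flag} give $1\le2\lambda(w/2)$, which is \eqref{eq:EFF}. Also,
\[
\binom n{w/2}\Big/\binom w{w/2}\le(n+1)\,2^{n\varphi_2(w/n)},
\]
and the strictly concave function $\varphi_2$ attains its maximum $\log_2(5/4)$ at $2/5$. Therefore $w/n\to2/5$ and $\lambda(w/2)\le e^{\theta_nn}$. The ratio $\lambda(t+1)/\lambda(t)=(n-t)/(w-t)$ tends to $4$ at $t=w/2$. Multiplying these ratios, we get
\begin{equation}\label{eq:lambda}
\lambda(w/2+s)\le4^s\exp\bigl(O(s^2/n)+\theta_nn\bigr)\qquad\text{for all integers } s \text{ with }|s|\le n/10 .
\end{equation}

\paragraph{Parameters.} Fix the absolute constants
\[
K=15e^{250000},\qquad\tau=\frac2\pi\arcsin\frac1K,\qquad\delta=\frac\tau{16},\qquad\zeta=\frac{\delta^2}{1000},
\]
and fix $\varepsilon\in(0,1)$ with $\varepsilon\ln(1/\varepsilon)+15\varepsilon\le\zeta$. Let $\gamma>0$ be small, and put
\[
h=\lfloor\gamma n\rfloor,\qquad m=\frac w2+h,\qquad\kappa=\frac{4h}m,\qquad k=\lfloor\varepsilon h\rfloor,\qquad D=\lfloor h/100\rfloor .
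\]
\emph{For the rest of this section, $o(1)$ denotes a quantity that tends to $0$ when first $n\to\infty$ and then $\gamma\to0$}, uniformly over all sets and indices involved. All inequalities are asserted for sufficiently small $\gamma$ and for $n$ sufficiently large in terms of $\gamma$. For example, $m=(1/5+o(1))n$, and \eqref{eq:lambda} gives
\begin{equation}\label{eq:lambda2}
\lambda(w/2+s)\le4^se^{o(h)}\qquad\text{for }|s|\le12h .
\end{equation}

\paragraph{The experiment.} Let $(x,A)$ be a random $m$-flag, which we call the \emph{base}. Let $G$ contain each point of $A$ independently with probability $\kappa$, and put $T=A\setminus G$. Conditioned on $|T|=t$, the pair $(x,T)$ is a random $t$-flag. We write $\E$ for expectation over the whole experiment. For a fixed base, $\E_G$ and $\|\cdot\|_G$ denote the expectation and the $L^2$ norm with respect to $G$. Let $W$ be the event $h<|G|\le12h$.

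We compare the experiment with product measures on the subsets of $[n]$, of densities
\[
u_0=\frac mn,\qquad u_1=\frac{w/2+\delta h}n,\qquad u=(1-\kappa)u_0=\frac{w/2-3h}n .
\]
If $u'$ is one of these and $|t-w/2|\le12h$, then a binomial variable with parameters $n$ and $u'$ equals $t$ with probability at least $(n+1)^{-1}e^{-O(h^2/n)}=e^{-o(h)}$. Hence, if $X$ is a random set which, conditioned on its size, is the second entry of a random flag, then
\begin{equation}\label{eq:compare}
\Pr[X=U]\le e^{o(h)}\,q(U)\,\pi_{u'}(U)\qquad\text{whenever }\bigl||U|-w/2\bigr|\le12h .
\end{equation}

\subsection*{Step 1: Pairs of members and their boxes}

\begin{proposition}\label{prop:pairs}
There are an integer $N\ge4^he^{-o(h)}$ and a set $\mc G$ of bases, of probability at least $1/2$, with the following property. For each $(x,A)\in\mc G$ there are sets $Y_1,\dots,Y_N\subseteq A$ such that
\begin{enumerate}[(a)]
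\item $A\setminus Z$ is private whenever $Z\subseteq Y_a$ for some $a$;
\item $|Y_a|=(\frac14+o(1))m$ for all $a$, and $|Y_a\cap Y_b|=(\frac1{16}+o(1))m$ for all $a\ne b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $B=x\setminus A$, so that $(x,B)$ is a random $(w/2-h)$-flag. Let $\eta=\gamma^{1/3}$. Call $(x,B)$ \emph{crowded} if some member $y\ne x$ contains $B$ and satisfies $|(x\cap y)\setminus B|\ge(\frac14+\eta)m$.

We first show that crowded flags are rare. Add $s=\lfloor\gamma^{1/2}n\rfloor$ random points of $A$ to $B$, and note that $h\le s\le\eta m/2$. If $(x,B)$ is crowded, then all the new points lie in $y$ with probability at least $(\frac14+\frac\eta2)^s$, and in that case the enlarged set is not private. By Lemma~\ref{lem:flag}(ii) and \eqref{eq:lambda},
\[
\Pr[\text{crowded}]\cdot4^{-s}(1+2\eta)^s\le\lambda(w/2+h-s)\le4^{-s}e^{O(h)} .
\]
Since $\eta s$ has order $\gamma^{5/6}n$, it follows that $\Pr[\text{crowded}]=o(1)$.

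Let $N_0=1/(10\lambda(w/2-h))$, which is at least $4^he^{-o(h)}$. By Lemma~\ref{lem:flag}(i), we have $\deg(B)>N_0$ with probability at least $9/10$. Given $B$, the member $x$ is uniform among those containing $B$. So, by Markov's inequality, with probability $1-o(1)$ the flag $(y,B)$ is crowded for at most half of the members $y\supseteq B$. Let $\mc G$ consist of the bases for which both events hold.

Fix a base in $\mc G$, and let $\mc Y$ be the set of members $y\supseteq B$ for which $(y,B)$ is not crowded. Then $|\mc Y|\ge N_0/2$. Put $\Omega=[n]\setminus B$ and $\beta=m/|\Omega|=\frac14+o(1)$. For $y\in\mc Y$ define
\[
\mathbf v_y=\one_{y\setminus B}-\beta\one_\Omega\in\R^\Omega .
\]
Then $\|\mathbf v_y\|^2\le m$. For distinct $y,y'\in\mc Y$ we have
\[
\langle\mathbf v_y,\mathbf v_{y'}\rangle=|(y\cap y')\setminus B|-\beta m\le\eta'm,\qquad\text{where }\eta'=\eta+|\beta-\tfrac14|=o(1).
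\]
For $Z\subseteq A$ we have $\langle\one_Z,\mathbf v_y\rangle=|Z\cap y|-\beta|Z|$. By Lemma~\ref{lem:vectors}, all but at most $1/\eta$ members $y\in\mc Y$ satisfy
\begin{equation}\label{eq:typical}
\bigl||Z\cap y|-\beta|Z|\bigr|\le2\sqrt{\eta'}\,m .
\end{equation}
Delete from $\mc Y$ the member $x$, if present, and the exceptions to \eqref{eq:typical} for $Z=A$. Then repeatedly pick a remaining member $y_a$, put $Y_a=y_a\cap A$, and delete $y_a$ together with the exceptions for $Z=Y_a$. Each round deletes at most $1+1/\eta$ members. So we obtain $N\ge4^he^{-o(h)}$ sets, and they satisfy (b).

Finally, if $Z\subseteq Y_a$, then $B\cup Z$ lies in both $x$ and $y_a$. Its complement $A\setminus Z$ in $x$ is therefore private, which is (a).
\end{proof}

Taking $Z=\emptyset$ in (a) shows that $A$ is private for every base in $\mc G$. By \eqref{eq:lambda2} and \eqref{eq:compare},
\begin{equation}\label{eq:crude}
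\Pr[(x,A)\in\mc G\text{ and }A=U]\le e^{2h}\pi_{u_0}(U)\qquad\text{for all }U\subseteq[n].
\end{equation}

We now put a distribution on the boxes. Fix a base in $\mc G$. For $i\in A$ let
\[
\xi_i=\frac{\one[i\in G]-\kappa}{1-\kappa},\qquad c_a(i)=4\cdot\one[i\in Y_a]-1 .
\]
The $\xi_i$ are independent, with mean $0$ and variance $\nu=\kappa/(1-\kappa)$. Define
\[
p_a=\prod_{i\in A}\bigl(1+c_a(i)\xi_i\bigr),\qquad p=\frac1N\sum_{a=1}^Np_a,\qquad\tp=p^{\le k},
\]
where degrees are taken with respect to $G$. The function $p_a$ is the density, relative to the law of $G$, of a random subset of $Y_a$ that contains each point independently with probability $4\kappa$. Thus $p\ge0$ and $\E_Gp=\E_G\tp=1$. By Proposition~\ref{prop:pairs}(a),
\begin{equation}\label{eq:support}
T\text{ is private whenever }p>0 .
\end{equation}
For bases outside $\mc G$ we set $p=\tp=0$.

\begin{proposition}\label{prop:density}
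For every base in $\mc G$ the following hold.
\begin{enumerate}[(a)]
\item On the event $W$ we have $|\tp|\le e^{13\zeta h}$. Moreover, $\E_G\bigl[\one_{W^c}(\tp^2+|\tp|p)\bigr]\le e^{-h}$.
\item $\|\tp\|_G\le e^{0.05h}$ and $\|\tp\,p^{>D}\|_G\le e^{600h}$.
\item $\|p^{\le D}-\tp\|_G\le e^{-0.6h}$.
\item $\E_G\bigl[4^{h-|G|}p^2\bigr]\le e^{o(h)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Expanding over subsets of $A$ gives
\begin{equation}\label{eq:expand}
p=\sum_{I\subseteq A}\Bigl(\frac1N\sum_a\prod_{i\in I}c_a(i)\Bigr)\prod_{i\in I}\xi_i ,
\end{equation}
and the coefficient indexed by $I$ is at most $3^{|I|}$ in absolute value.

(a) Since $\sum_i|\xi_i|\le|G|+\nu m\le|G|+5h$, the choice of $\varepsilon$ gives
\[
|\tp|\le\varepsilon^{-k}\prod_{i\in A}\bigl(1+3\varepsilon|\xi_i|\bigr)\le e^{\zeta(h+|G|)} .
\]
This proves the first assertion. Under the law of $G$, and also under each density $p_a$, the size $|G|$ is a binomial variable $X$ with mean $(4+o(1))h$. For such a variable,
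\begin{align*}
\Pr[X\le h]&\le4^h\,\E4^{-X}\le e^{-1.6h},\\
\E\bigl[e^{2\zeta X}\one_{X>12h}\bigr]&\le e^{-12(1-2\zeta)h}\,\E e^X\le e^{-5h}.
\end{align*}
The expectation in (a) is therefore at most $2(e^{4\zeta h-1.6h}+e^{2\zeta h-5h})\le e^{-h}$.

(b) The first bound follows from (a). For the second, both $|\tp|$ and $|p^{>D}|$ are at most $\prod_i(1+3|\xi_i|)$, and
\[
\E_G\prod_{i\in A}(1+3|\xi_i|)^4=\bigl(256\kappa+(1-\kappa)(1+3\nu)^4\bigr)^m\le e^{268\kappa m}=e^{1072h}.
\]

(c) Let $e_j(a,b)$ be the coefficient of $z^j$ in $\prod_{i\in A}(1+z\,c_a(i)c_b(i))$. By \eqref{eq:expand} and Parseval's identity,
\[
\|p^{=j}\|_G^2=\frac1{N^2}\sum_{a,b}\nu^je_j(a,b).
\]
For $a=b$ we have $\nu^je_j(a,a)\le(9\nu m)^j/j!\le(37h)^j/j!$. Also,
\[
\sum_{j\le D}\frac{(37h)^j}{j!}\le3700^De^{h/100}\le e^{0.1h}.
\]
So the terms with $a=b$ contribute at most $e^{0.1h}/N\le e^{-1.25h}$ to $\sum_{k<j\le D}\|p^{=j}\|_G^2$.

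For $a\ne b$, Proposition~\ref{prop:pairs}(b) gives
\[
\sum_{i\in A}c_a(i)c_b(i)=16|Y_a\cap Y_b|-4|Y_a|-4|Y_b|+m=o(m).
\]
Let $L=e^{2/\varepsilon}$, which is an absolute constant. We have $|1+\sigma|\le\exp(\re\sigma+|\sigma|^2/2)$ for every complex $\sigma$. Hence, on the circle $|z|=L\nu$,
\[
\Bigl|\prod_{i\in A}\bigl(1+z\,c_a(i)c_b(i)\bigr)\Bigr|\le\exp\bigl(L\nu\cdot o(m)+41L^2\nu^2m\bigr)=e^{o(h)} .
\]
By Cauchy's estimate, $\nu^j|e_j(a,b)|\le L^{-j}e^{o(h)}\le e^{-2h+o(h)}$ for every $j>k$. Adding the two contributions gives $\|p^{\le D}-\tp\|_G^2\le e^{-1.2h}$.

(d) The expectation $\E_G[4^{-|G|}p_ap_b]$ is a product over $i\in A$ of the nonnegative numbers
\begin{align*}
&\tfrac\kappa4\bigl(1+c_a(i)\bigr)\bigl(1+c_b(i)\bigr)+(1-\kappa)\bigl(1-\nu c_a(i)\bigr)\bigl(1-\nu c_b(i)\bigr)\\
&\qquad=1+\kappa\bigl(4\cdot\one[i\in Y_a\cap Y_b]-1-c_a(i)-c_b(i)\bigr)+O(\kappa^2).
\end{align*}
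Since $\sum_ic_a(i)=o(m)$ for every $a$, the product is at most $\exp\bigl(\kappa(4|Y_a\cap Y_b|-m)+o(h)\bigr)$. This is $e^{o(h)}$ if $a=b$, and $e^{-3h+o(h)}$ if $a\ne b$. Therefore
\[
\E_G\bigl[4^{h-|G|}p^2\bigr]\le4^he^{o(h)}\bigl(N^{-1}+e^{-3h}\bigr)\le e^{o(h)}. \qedhere
\]
\end{proof}

Next we show that $T$ is well spread relative to $\pi_u$, with or without the weight $p$. Here $\one_{\mc G}$ indicates that the base lies in $\mc G$.

\begin{proposition}\label{prop:spread}
For every complex-valued function $f$ on the subsets of $[n]$,
\[
\E\bigl[\one_W\,p\,|f(T)|\bigr]\le e^{o(h)}\|f\|_{L^2(\pi_u)}
\qquad\text{and}\qquad
\E\bigl[\one_W\one_{\mc G}\,|f(T)|\bigr]\le e^{o(h)}\|f\|_{L^2(\pi_u)} .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:support} and Cauchy--Schwarz, the square of the first expectation is at most
\[
\E\bigl[4^{h-|G|}p^2\bigr]\cdot\E\bigl[\one_W\,\one[T\text{ is private}]\,4^{|G|-h}|f(T)|^2\bigr].
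\]
The first factor is at most $e^{o(h)}$, by Proposition~\ref{prop:density}(d). In the second factor, $|T|=w/2+h-|G|$, so a private $T$ has $q(T)\le4^{h-|G|}e^{o(h)}$ by \eqref{eq:lambda2}. By \eqref{eq:compare}, the second factor is at most $e^{o(h)}\|f\|^2_{L^2(\pi_u)}$.

For the second inequality, let
\[
\mu(U)=\frac{\E\bigl[\one_W\one_{\mc G}\one[T=U]\bigr]}{\pi_u(U)} .
\]
By Cauchy--Schwarz, it suffices to show that $\|\mu\|^2_{L^2(\pi_u)}=\E[\one_W\one_{\mc G}\,\mu(T)]$ is at most $e^{o(h)}$. Deleting each point with probability $\kappa$ turns $\pi_{u_0}$ into $\pi_u$, so \eqref{eq:crude} gives $\mu\le e^{2h}$. By \eqref{eq:compare} we also have $\mu\le e^{o(h)}q$.

By \eqref{eq:lambda2}, there is a $\Lambda=e^{o(h)}\ge1$ such that $\lambda(w/2+s)\le\Lambda4^s$ for $|s|\le2h$. On $W$ we have $|T|<w/2$. So Lemma~\ref{lem:flag}(iii), applied for each possible size of $T$ with $t'=w/2+s$, gives
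\[
\Pr\bigl[W\text{ holds and }q(T)\ge2\Lambda4^s\bigr]\le2\Lambda4^{-s}\qquad(s=0,1,\dots,2h).
\]
Since $4^{2h}\ge e^{2h}$, we conclude that
\[
\E\bigl[\one_W\min\{q(T),e^{2h}\}\bigr]\le2\Lambda+\sum_{s=0}^{2h}2\Lambda4^{s+1}\cdot2\Lambda4^{-s}=e^{o(h)}. \qedhere
\]
\end{proof}

\subsection*{Step 2: A function that detects private sets}

Let $S^*\sim\pi_{u_1}$, and form $T^*\sim\pi_u$ by keeping each point of $S^*$ independently with probability $u/u_1$. Define
\[
g(U)=\Pr\bigl[\deg(S^*)\ge1\mid T^*=U\bigr].
\]

\begin{proposition}\label{prop:detect}
If $U$ is private, then $g(U)\le e^{-h}$. On the other hand, in our experiment,
\[
\Pr\bigl[g(T)<e^{-3\delta h}\bigr]\le e^{-\delta^2h/20}.
\]
\end{proposition}

\begin{proof}
Given $T^*=U$, the set $S^*$ consists of $U$ and of each other point independently with probability $(u_1-u)/(1-u)\ge3h/n$. If $U$ is private, then $\deg(S^*)\ge1$ forces $S^*$ to lie in the unique member containing $U$. Hence $g(U)\le(1-3h/n)^{n-w}\le e^{-h}$.

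For the second assertion, generate $T$ in two rounds. First keep each point of $A$ with probability $u_1/u_0$, obtaining a set $S$. Then keep each point of $S$ with probability $u/u_1$. Conditioned on its size, $S$ is the second entry of a random flag. The variable $|A\setminus S|$ is binomial with mean $(1-\delta)h$. By the Chernoff bound, we have
\begin{equation}\label{eq:size}
\delta h/2\le|S|-w/2\le3\delta h/2
\end{equation}
except with probability $2e^{-\delta^2h/12}$. By Lemma~\ref{lem:flag}(ii) and \eqref{eq:lambda2}, the probability that \eqref{eq:size} holds and $S$ is not private is at most $2^{-\delta h}e^{o(h)}$.

If $U$ is private and its size is as in \eqref{eq:size}, then \eqref{eq:lambda2} and \eqref{eq:compare} give $\Pr[S=U]\le8^{\delta h}e^{o(h)}\pi_{u_1}(U)$. The set $T$ arises from $S$ in the same way as $T^*$ arises from $S^*$. So the probability that $S$ is such a set and $g(T)<e^{-3\delta h}$ is at most
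\[
8^{\delta h}e^{o(h)}\Pr\bigl[\deg(S^*)\ge1\text{ and }g(T^*)<e^{-3\delta h}\bigr]\le8^{\delta h}e^{o(h)}e^{-3\delta h},
\]
where the last step uses the definition of $g$. The three bounds add up to at most $e^{-\delta^2h/20}$.
\end{proof}

We now place $g$ in an analytic family. Apply \eqref{eq:subsample} with $u'=u_1$. Here $1-\rho^2\ge3h/n$, so $\rho\le e^{-h/n}$. The function $\one[\deg(\cdot)\ge1]$ has norm at most $1$ in $L^2(\pi_{u_1})$. Hence there are real numbers $b_J$ with $\sum_Jb_J^2\le1$ such that the functions
\[
g_z=\sum_{J\subseteq[n]}b_J\,e^{-z|J|h/n}\,\psi^u_J\qquad(z\in\mathbb C)
\]
satisfy $g_1=g$. For a fixed base, let $\Gamma_z$ denote the function $G\mapsto g_z(A\setminus G)$.

\begin{proposition}\label{prop:smooth}
\leavevmode
\begin{enumerate}[(a)]
\item If $\re z\ge0$, then $\|g_z\|_{L^2(\pi_u)}\le1$.
\item If $z\ge1$ is real, then $0\le g_z\le1$.
\item If $z\ge K$ is real and $j\ge0$ is an integer, then $\E\bigl[\one_{\mc G}\|\Gamma_z^{>j}\|_G^2\bigr]\le e^{2h}(K/15)^{-j}$.
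\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is Parseval's identity. For real $z\ge1$, the function $g_z$ is the image of $g$ under a noise operator, which gives (b).

In (c), the quantity $\|\Gamma_z^{>j}\|_G^2$ is nonnegative and depends only on the set $A$. By \eqref{eq:crude}, it suffices to bound its mean by $(K/15)^{-j}$ when $A\sim\pi_{u_0}$ and $G$ contains each point of $A$ independently with probability $\kappa$. In this product space, write $\psi^u_{\{i\}}(A\setminus G)=P_i+Q_i$, where $P_i$ is the conditional expectation given $A$ and
\[
Q_i=-\one[i\in A]\,\frac{\one[i\in G]-\kappa}{\sqrt{u(1-u)}} .
\]
The pairs $(P_i,Q_i)$ are independent, and $\E P_i=\E Q_i=\E P_iQ_i=0$. Moreover, $\E P_i^2=1-\sigma$ and $\E Q_i^2=\sigma$, where
\[
\sigma=\frac\kappa{1-u}=(25+o(1))\frac hn\le\frac{30h}n .
\]
The products $\prod_{i\in J\setminus I}P_i\prod_{i\in I}Q_i$, for $I\subseteq J\subseteq[n]$, are therefore pairwise orthogonal. For fixed $A$, such a product is either zero or a multiple of $\prod_{i\in I}\xi_i$. So the mean of $\|\Gamma_z^{>j}\|_G^2$ equals
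\[
\sum_Jb_J^2\,e^{-2z|J|h/n}\Pr\bigl[\mathrm{Bin}(|J|,\sigma)>j\bigr].
\]
By Markov's inequality applied to $(K/15)^{\mathrm{Bin}(|J|,\sigma)}$, the last probability is at most
\[
(K/15)^{-j}e^{K\sigma|J|/15}\le(K/15)^{-j}e^{2K|J|h/n}.
\]
Since $z\ge K$ and $\sum_Jb_J^2\le1$, this proves (c).
\end{proof}

\subsection*{Step 3: Analytic continuation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the entire function
\[
\Phi(z)=\E\bigl[\one_W\,\tp\,(\tp-p)\,g_z(T)\bigr].
\]
We estimate it in three places.

\begin{itemize}
\item \emph{On the half-plane $\re z\ge0$.} Propositions~\ref{prop:density}(a), \ref{prop:spread} and \ref{prop:smooth}(a) give
\begin{equation}\label{eq:half}
|\Phi(z)|\le\bigl(e^{26\zeta h}+e^{13\zeta h}\bigr)e^{o(h)}\le e^{27\zeta h}.
\end{equation}

\item \emph{On the ray $z\ge K$.} Here $0\le g_z\le1$. By Proposition~\ref{prop:density}(a), dropping the factor $\one_W$ changes $\Phi(z)$ by at most $e^{-h}$. Fix a base in $\mc G$ and write $p-\tp=(p^{\le D}-\tp)+p^{>D}$. By parts (b) and (c) of Proposition~\ref{prop:density},
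\[
\bigl|\E_G[\tp\,(p^{\le D}-\tp)\,\Gamma_z]\bigr|\le e^{0.05h}e^{-0.6h}=e^{-0.55h}.
\]
The product $\tp\,\Gamma_z^{\le D-k}$ has degree at most $D$, so it is orthogonal to $p^{>D}$. Therefore
\[
\bigl|\E_G[\tp\,p^{>D}\,\Gamma_z]\bigr|=\bigl|\E_G[\tp\,p^{>D}\,\Gamma_z^{>D-k}]\bigr|\le e^{600h}\,\|\Gamma_z^{>D-k}\|_G .
\]
We have $D-k\ge h/200$. By Cauchy--Schwarz and Proposition~\ref{prop:smooth}(c), the bases in $\mc G$ contribute at most $e^{601h}(K/15)^{-h/400}=e^{-24h}$ to the average of this term. Altogether,
\begin{equation}\label{eq:rayb}
|\Phi(z)|\le e^{-h}+e^{-0.55h}+e^{-24h}\le e^{-h/2}.
\end{equation}

\item \emph{At the point $z=1$.} By \eqref{eq:support} and Proposition~\ref{prop:detect}, we have $g(T)\le e^{-h}$ whenever $p>0$. Hence
\[
\bigl|\E[\one_W\,\tp\,p\,g(T)]\bigr|\le e^{13\zeta h-h}.
\]
On the other hand, $\E_G\tp^2\ge(\E_G\tp)^2=1$ for every base in $\mc G$, so $\E\tp^2\ge1/2$. Propositions~\ref{prop:density}(a) and \ref{prop:detect} now give
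\[
\E\bigl[\one_W\,\tp^2g(T)\bigr]\ge e^{-3\delta h}\Bigl(\frac12-e^{-h}-e^{26\zeta h}e^{-\delta^2h/20}\Bigr)\ge\frac14e^{-3\delta h},
\]
because $26\zeta<\delta^2/20$. It follows that
\begin{equation}\label{eq:lower}
\Phi(1)\ge e^{-4\delta h}.
\end{equation}
\end{itemize}

Finally, apply Lemma~\ref{lem:ray} with the bounds \eqref{eq:half} and \eqref{eq:rayb}. Since $\tau=16\delta$ and $27\zeta<\delta$, we get
\[
|\Phi(1)|\le e^{27\zeta h-\tau h/2}\le e^{-7\delta h}.
\]
This contradicts \eqref{eq:lower} and proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:r}}\label{sec:r}

We recall the recursion of \cite{DR82} and check that it is strictly monotone.

\begin{proof}[Proof of Theorem~\ref{thm:r}]
The case $r=2$ is Theorem~\ref{thm:main}. Let $r\ge3$, and assume that $R_{r-1}<\overline R_{r-1}$. For $R\ge0$ define
\[
F_r(R)=\max_{0\le\alpha\le1}\min\{\varphi_r(\alpha),\,(1-\alpha)R\}.
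\]

We first show that $R_r\le F_r(R_{r-1})$. Take a sequence of $r$-cover-free families whose rates tend to $R_r$. Without changing the limiting rate, we may assume that all $M$ members have the same size $w$, that $r$ divides $w$, and that $w/n\to\alpha$. Every partition of a member into $r$ equal parts has a private part. So Lemma~\ref{lem:flag}(i) gives $1/r\le\lambda(w/r)$, and hence $R_r\le\varphi_r(\alpha)$. Deleting the points of one member from all the others leaves $M-1$ distinct sets, which form an $(r-1)$-cover-free family on $n-w$ points. Hence $R_r\le(1-\alpha)R_{r-1}$, as required.

It remains to show that $F_r$ is strictly increasing on $[0,\overline R_{r-1}]$. Put $a_r=(r-1)^{r-1}/r^r$. The function $\varphi_r$ is strictly concave, it vanishes at $0$, and it attains its maximum
\[
\mu_r=\log_2(1+a_r)\qquad\text{at}\qquad\alpha_r=\frac{ra_r}{1+a_r}.
\]
We claim that $\mu_r>(1-\alpha_r)\mu_{r-1}$. For $r=3$ this follows from
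\[
\log_2\tfrac{31}{27}>0.199>0.198>\tfrac{19}{31}\log_2\tfrac54 .
\]
For $r\ge4$ we have $1/e<ra_r\le27/64$ and $a_r\le27/256$, so $1-\alpha_r<0.67$. By concavity of the logarithm, $\mu_r/\mu_{r-1}\ge a_r/a_{r-1}$. This ratio equals $729/1024$ for $r=4$, and is at least $\frac45\cdot\frac{64}{27e}>0.69$ for $r\ge5$. The claim follows.

Since $\overline R_{r-1}\le\mu_{r-1}$, the claim shows that for $0\le R\le\overline R_{r-1}$ the line $(1-\alpha)R$ meets the graph of $\varphi_r$ at a unique point of $[0,\alpha_r)$. The function $\varphi_r$ is strictly increasing on this interval. So $F_r(R)$ is the height of the intersection point, and this height increases strictly with $R$. Therefore
\[
R_r\le F_r(R_{r-1})<F_r(\overline R_{r-1})=\overline R_r. \qedhere
\]
\end{proof}

\end{document}
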